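\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lemma}{Lemma}
\newtheorem*{corA}{Corollary A}
\newtheorem*{corB}{Corollary B}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newenvironment{pf}{\paragraph{{\sc Proof}}}{\qed\par\medskip}
\newcommand{\IC}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\LL}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\OO}{\mathcal O}
\newcommand{\Q}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\Y}{\mathcal Y}
\newcommand{\W}{\mathcal W}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\lv}{\mathfrak l}
\newcommand{\mm}{\mathfrak m}
\newcommand{\vac}{\mathbf 1}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\wgt}{\operatorname{wt}}

\begin{document}

\title{Stokes phenomena, associated varieties and tensor functors}
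\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a strongly finitely generated vertex operator algebra, and $x$ a point of its associated variety. If the completion of $V$ at $x$ admits a contracting dilation, it is also the completion of a graded vertex algebra $V_x$, and each $C_1$--cofinite $V$--module $M$ determines a $V_x$--module $M_x$. We prove that $M\mapsto M_x$ is a tensor functor. Its tensor structure is the connection matrix of an irregular differential equation, and its failure to be braided is a Stokes matrix. No rigidity, semisimplicity or reducedness is assumed. For an affine vertex algebra and a regular semisimple $x$, the equation is the dynamical KZ equation from which Toledano Laredo constructed the quantum group. As applications, we obtain a braided tensor functor from the $C_1$--cofinite modules of any quasi--lisse vertex operator algebra to the modules of a $C_2$--cofinite vertex algebra, and tensor functors of restriction to a Levi subalgebra for affine vertex algebras and principal $W$--algebras at every non--critical level.
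\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{} % 1.1
Let $\g$ be a complex simple Lie algebra, $\h$ a Cartan subalgebra, $\Omega\in\g\otimes\g$ the Casimir tensor, and $\mu\in\h$ a regular element. The dynamical KZ connection
\[d-\left(\mathsf h\,\frac{\Omega}{z}+\mu^{(1)}\right)dz\tag{1.1}\]
is Fuchsian at $0$ and irregular at $\infty$. Toledano Laredo \cite{TL} proved that the matrix relating its canonical solutions at these two points is a twist which trivialises the KZ associator, and so produces the quantum group. Toledano Laredo and Xu \cite{TLX} identified the resulting $R$--matrix with a Stokes matrix of (1.1), and the semiclassical limit of the construction with Boalch's linearisation of the dual Poisson--Lie group \cite{Bo}.

In categorical terms, the irregular singularity gives a tensor functor from modules over the affine algebra of $\g$ to modules over that of $\h$. The aim of this paper is to show that this is an instance of a theorem about vertex algebras, in which no Lie algebra appears.

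\subsection{} % 1.2
The solutions of (1.1) are conformal blocks in which the currents tend to a constant at infinity. Such boundary conditions make sense for any vertex operator algebra $V$. They are the points of its associated scheme $X=\operatorname{Spec}V/C_2(V)$ \cite{A}, which we assume to be of finite type.

A point $x\in X$ defines completions $\wh V$ and $\wh M$ of $V$ and of its modules. The operator $L_0$ moves $x$. We call $x$ {\it homogeneous} if the conformal vector can be replaced by an element of $\wh V$ which generates the same translations, and whose dilations contract the reduced germ of $X$ to $x$ (see 2.3). The finite vectors for these dilations then form a vertex algebra $V_x\subset\wh V$, and $V_x$--modules $M_x\subset\wh M$.

The old and new translation operators agree on $\wh V$, but not on $\wh M$. Their difference is an endomorphism $P$ of the module $M_x$, which plays the role of $\mu$. Let $M_x[c]$, $c\in\IC$, be its generalised eigenspaces. We order $\IC$ by declaring that $\alpha>0$ if $\operatorname{Im}\alpha>0$ or $\alpha\in\mathbb R_{>0}$.

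\subsection{} % 1.3
Let $\C(V)$ be the category of $C_1$--cofinite $V$--modules. It is a braided monoidal category under the fusion product $\boxtimes$ \cite{H}. Our main result is the following.

\begin{thm}
Let $x\in X$ be homogeneous. For $M,N\in\C(V)$, there is an intertwining operator of $V_x$--modules
\[\Y_x:M_x\otimes N_x\longrightarrow(M\boxtimes N)_x[\log z]\{z\}\]
which is natural in $M,N$, and has the following properties.
\begin{enumerate}
\item $\Y_x$ is universal. Thus $(M\boxtimes N)_x$ is the fusion product $M_x\boxtimes N_x$.
\item Products and iterates of the operators $\Y_x$ converge, and are identified by the image of the associativity constraint of $\C(V)$. The unit constraints are preserved.
\item The image of the braiding of $M$ and $N$ is $\sigma^x\circ S$, where $\sigma^x$ is the braiding of $M_x$ and $N_x$, and the Stokes matrix $S\in\operatorname{Aut}(M_x\boxtimes N_x)$ satisfies
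\[(S-1)\bigl(M_x[c]\boxtimes N_x[c']\bigr)\subset\bigoplus_{\alpha>0}M_x[c+\alpha]\boxtimes N_x[c'-\alpha]\]
\end{enumerate}
\end{thm}

We summarise (1) and (2) by saying that $M\mapsto M_x$ is a {\it tensor functor}, and call it {\it braided} if $S=1$. When $V_x$ is itself a vertex operator algebra, these are the usual notions for a functor $\C(V)\to\C(V_x)$. The formulation above also covers the case where the weights of $V_x$ are not non--negative integers.

The scheme $X$ may be singular or non--reduced at $x$. Accordingly, the theorem does not in general trivialise the associator of $V$. It transforms it into the associator of $V_x$.

\subsection{} % 1.4
Recall that $V$ is {\it quasi--lisse} if $X$ has finitely many symplectic leaves \cite{AK}.

\begin{corA}
Let $V$ be quasi--lisse, and $x$ a point of an open leaf. Then $x$ is homogeneous, and $V_x$ is the tensor product of a $\beta\gamma$ system and a $C_2$--cofinite vertex algebra $W$. Removing the $\beta\gamma$ factor from $M_x$ gives a braided tensor functor from $\C(V)$ to $W$--modules.
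\end{corA}

Let now $\kappa$ be a non--critical level for $\g$, and $\lv\subset\g$ a Levi subalgebra. Set $\kappa_\lv=\kappa+\frac12(\kappa^\circ_\g-\kappa^\circ_\lv)$, where $\kappa^\circ$ denotes the Killing form. Write $V^\kappa(\g)$ and $\W^\kappa(\g)$ for the universal affine vertex algebra and the principal $W$--algebra.

\begin{corB}
If $V$ is a quotient of $V^\kappa(\g)$ or $\W^\kappa(\g)$, every point of $X$ is homogeneous. Each $\mu\in\h$ with centraliser $\lv$ gives tensor functors
\[\C(V^\kappa(\g))\longrightarrow\C(V^{\kappa_\lv}(\lv))
\qquad\text{and}\qquad
\C(\W^\kappa(\g))\longrightarrow\C(\W^{\kappa_\lv}(\lv))\]
which preserve the braiding up to a unipotent Stokes matrix.
\end{corB}

The case of $V^\kappa(\g)$ and $\lv=\h$ is governed by (1.1).

\subsection{} % 1.5
The proof runs as follows. We define conformal blocks with boundary condition $x$ at infinity, up to any finite order. On two points, they are the solutions of a differential equation. Expanding them at $z=0$ gives the dual of $(M\boxtimes N)_x$. At $z=\infty$, the equation is formally isomorphic to the one for $V_x$, because $V$ and $V_x$ are dense in the same algebra. Borel summation of this isomorphism gives $\Y_x$.

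Associativity is the main difficulty, since there is no explicit equation to work with. A block on three points has two iterated asymptotic expansions, one for each bracketing. We construct a third expansion, valid when the two distances between consecutive points are each bounded by a power of the other, and match it with the first two.

\subsection{} % 1.6
The idea of obtaining a tensor structure from a connection matrix, and a braiding from a Stokes matrix, is taken from \cite{TL,TLX}. Xu has developed it further for $\mathfrak{gl}_n$ \cite{Xu1,Xu2}. For degenerate Virasoro fields, the relation between irregular blocks and $R$--matrices appears in the work of Gaiotto and Witten \cite{GW}, and Nagoya \cite{Ng} constructed formal Virasoro blocks at an irregular point.

Completing at a point and taking finite vectors is modelled on the constructions of Losev \cite{Lo} and Bezrukavnikov--Etingof \cite{BE} for associative algebras. Vertex algebras were localised in \cite{AKM}. In physics, the passage from $V$ to $V_x$ is known as Higgsing \cite{CGS}, and a $C_2$--cofinite algebra at a generic point was predicted by Beem, Meneghelli and Rastelli \cite{BMR}. Our contribution is the compatibility of this passage with fusion.

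The closest tensor functors in the literature known to us are related to Drinfeld--Sokolov reduction. They concern $\mathfrak{sl}_2$ at admissible levels \cite{MY,Xs}, and irrational levels \cite{CDN,Irr}. Lentner \cite{Le} derives quantum groups from free field realisations, under hypotheses on the module category. Theorem 1.3 needs no information on the module category.

Homogeneity is a hypothesis. We verify it in the cases above, and do not claim it for all $V$ and $x$. We also do not prove that $M\mapsto M_x$ is exact, or that it agrees with Drinfeld--Sokolov reduction when $V$ is affine and $x$ is nilpotent.

\subsection{Outline of paper} % 1.7
Section 2 constructs $V_x$ and $M_x$. Section 3 introduces the irregular blocks, and describes them at $0$ and, formally, at $\infty$. Parts (1) and (3) of Theorem 1.3 are proved in Section 4, and associativity in Section 5. Section 6 contains the applications. We write $\iota=\sqrt{-1}$, and refer to statements by the number of their subsection.

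\section{Completion at a point of the associated variety}

\subsection{Fusion products} % 2.1
Throughout, $V=\bigoplus_{n\geq0}V_n$ is a vertex operator algebra with $V_0=\IC\vac$, conformal vector $\omega$ and translation operator $\partial$. Let $C_2(V)$ be the span of the vectors $u_{(-2)}v$. The quotient $R=V/C_2(V)$ is a Poisson algebra, with product $u_{(-1)}v$ and bracket $u_{(0)}v$. We assume that $R$ is finitely generated, and set $X=\operatorname{Spec}R$.

The objects of $\C(V)$ are the grading--restricted generalised modules $M$ in which the vectors $b_{(-1)}m$, $b\in V_{>0}$, span a subspace $C_1(M)$ of finite codimension. Intertwining operators may involve logarithms. We use the following result, which builds on \cite{HLZ}.

\begin{thm}[\cite{H}]
For $M,N\in\C(V)$, there is an intertwining operator $\Y$ from $M\otimes N$ to a module $M\boxtimes N\in\C(V)$, which is universal among intertwining operators into objects of $\C(V)$. When paired with the graded dual, the series
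\[\Y(m_1,z_1)\Y(m_2,z_2)m_3\qquad\text{and}\qquad\Y(\Y(m_1,z_1-z_2)m_2,z_2)m_3\]
converge for $|z_1|>|z_2|>0$ and $|z_2|>|z_1-z_2|>0$ respectively. The category $\C(V)$ is braided monoidal. Its associativity constraint identifies these series for $z_1>z_2>z_1-z_2>0$, and its braiding is determined by
\[\sigma\,\Y(m,z)n=e^{zL_{-1}}\Y(n,e^{\pi\iota}z)m\tag{2.1}\]
\end{thm}

By universality, the coefficients of $\Y$ span $M\boxtimes N$.

\subsection{The filtration at $x$} % 2.2
Regard a closed point $x\in X$ as a linear form on $V$, with kernel $\mm$. For a module $M$, let $K^nM$ be the span of the monomials
\[b^1_{(-k_1)}\cdots b^r_{(-k_r)}m,\qquad b^i\in\mm,\quad k_i\geq1,\quad m\in M\]
whose {\it degree} $\sum_i(2k_i-1)$ is at least $n$. Thus $K^nM=M$ for $n\leq0$, $K^1V=\mm$, and $K^1V/K^2V=T^*_xX$. Set $F_x(M)=M/K^1M$.

\begin{lemma}
If $v\in K^qV$ and $k\in\mathbb Z$, then $v_{(k)}K^nM\subset K^{n+q-2k-2}M$. If $M\in\C(V)$, the quotients $M/K^nM$ are finite--dimensional.
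\end{lemma}
\begin{pf}
Assume first that $q\leq1$. The claim is clear for $v=\vac$, and holds by definition for $v\in\mm$ and $k<0$. For $k\geq0$, it follows by induction on the length of a monomial in $M$ from
\[[v_{(k)},b_{(-l)}]=\sum_{j\geq0}\binom kj(v_{(j)}b)_{(k-l-j)}\]
The general case follows by induction on the length of the monomial $v$ from
\[(b_{(-l)}v)_{(k)}=\sum_{j\geq0}(-1)^j\binom{-l}{j}\left(b_{(-l-j)}v_{(k+j)}-(-1)^lv_{(k-l-j)}b_{(j)}\right)\]
In particular, the class of a monomial of degree $n$ in $K^nM/K^{n+1}M$ only depends on the classes of the $b^i$ in $T^*_xX$ and of $m$ in $F_x(M)$. The latter space is spanned by any graded complement of $C_1(M)$, by induction on the weight.
\end{pf}

Let $\wh M=\varprojlim M/K^nM$, with its induced filtration. The products $v_{(k)}m$ extend continuously to $\wh V\times\wh M$. So does the Borcherds identity, since the terms of its infinite sums tend to zero uniformly by the lemma.

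\subsection{Homogeneous points} % 2.3
Let $\omega'\in\wh V$ be such that $\omega'_{(0)}=\partial$ on $\wh V$. Define operators on each $\wh M$ by
\[T=\omega'_{(0)},\qquad D=\omega'_{(1)},\qquad P=L_{-1}-T\]
By the commutator formula, $P$ commutes with the action of $\wh V$, and
\[[T,v_{(k)}]=-kv_{(k-1)},\qquad[D,v_{(k)}]=(Dv)_{(k)}-(k+1)v_{(k)},\qquad[D,T]=T\tag{2.2}\]
The operators $T$ and $P$ preserve the filtration. If $x\circ D=0$ on $\wh V$, so does $D$. It then induces a derivation of the completed local ring $\wh R$ at $x$, and hence of its reduced quotient.

\begin{defn}
The point $x$ is {\it homogeneous} if there is an $\omega'\in\wh V$ such that
\begin{enumerate}
\item[(H1)] $\omega'_{(0)}=\partial$ and $x\circ D=0$ on $\wh V$;
\item[(H2)] the eigenvalues of $D$ on $T^*_x(X_{\mathrm{red}})$ have positive real part.
\end{enumerate}
\end{defn}

Until Section 6, we fix such $x$ and $\omega'$.

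\subsection{The algebra $V_x$} % 2.4
For $M\in\C(V)$, the generalised eigenspaces of $D$ on the quotients $M/K^nM$ give a decomposition $\wh M=\prod_{r\in\IC}\wh M_r$.

\begin{prop}
For any real $t$, the sum of the $\wh M_r$ with $\operatorname{Re}r\leq t$ is finite--dimensional.
\end{prop}
\begin{pf}
Let $G^p\subset K^{2p}\wh M$ be the closed span of the vectors $b^1_{(-k_1)}\cdots b^r_{(-k_r)}m$ with $b^i\in V$, $k_i\geq1$ and $\sum(k_i-1)\geq p$. This is the closure of Li's filtration, and it is stable under $D$. By \cite{Li} and continuity, the operators $b_{(-k)}$, $k\geq1$, commute on $\bigoplus_pG^p/G^{p+1}$, and $b\mapsto\sum_kb_{(-k)}\tau^{k-1}$ is a ring homomorphism from $\wh R$ to power series in these operators. If $b$ is nilpotent in $\wh R$, each $b_{(-k)}$ is therefore nilpotent.

Lift bases of $T^*_xX$ and $F_x(M)$ to vectors $b_i\in K^1\wh V\cap\wh V_{\Delta_i}$ and $m_j\in\wh M_{r_j}$. The spaces $G^p/G^{p+1}$ are topologically spanned by monomials in the $(b_i)_{(-k)}$ applied to the $m_j$. The variable $(b_i)_{(-k)}$ has weight $\Delta_i+k-1$. If $\operatorname{Re}\Delta_i\leq0$, then $b_i$ vanishes in the reduced quotient of $\wh R$ by (H2). Thus the finitely many variables whose weight has non--positive real part are nilpotent. It follows that only finitely many non--zero monomials have a weight of real part at most $t$.
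\end{pf}

Set $M_x=\bigoplus_r\wh M_r$. By (2.2) and the proposition, $V_x$ is a vertex algebra, and $M_x$ is a $V_x$--module with translation operator $T$. The operators $T,D$ are the modes of the weight $2$ component $\omega_x\in V_x$ of $\omega'$. Since weight spaces are finite--dimensional, $M_x\cap K^n\wh M$ is the filtration which 2.2 attaches to the restriction of $x$ to $V_x$. Hence {\it $M$ and $M_x$ have the same completion}.

The endomorphism $P$ of $M_x$ has finitely many eigenvalues, namely those on $F_x(M)$. Since $T$ is nilpotent on $M/K^nM$, the operators $P$ and $L_{-1}$ have the same generalised eigenspaces there.

Let $\C(V_x)$ be the category of $V_x$--modules $W$ which are sums of finite--dimensional generalised eigenspaces of $D$, with weights of real part bounded below, and satisfy $\dim W/K^1W<\infty$ and $\bigcap_nK^nW=0$. Universality in Theorem 1.3 refers to this category. If $(V_x,\omega_x)$ is a vertex operator algebra as in 2.1, it is the category defined there.

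\section{Irregular conformal blocks}

\subsection{The connection} % 3.1
Let $M_1,\ldots,M_n\in\C(V)$, where $n=2$ or $3$, and $\M=M_1\otimes\cdots\otimes M_n$. Set $z_{ij}=z_i-z_j$, $\A=\IC[z_{ij}^{-1}]$ and $\OO=\IC[z_{ij}^{\pm1}]$. For $v\in V$, and a rational function $f(w)$ whose finite poles lie among the $z_i$, define an operator on $\M$ by
\[v[f]=\sum_i\operatorname{Res}_{w=z_i}f(w)\,Y^{(i)}(v,w-z_i)\,dw\]
If $b\in K^qV$ and $f=(w-z_{i_1})^{-1}\cdots(w-z_{i_k})^{-1}$, with $q,k\geq1$, we assign the {\it degree} $q+2k-2$ to $b[f]$. Such an operator acts on $\A\otimes\M$. Note that any $f=O(w^{-k})$ is a linear combination of such products with at least $k$ factors.

For $p\geq1$, let $\LL^p$ be the quotient of $\A\otimes\M$ by the images of all products of these operators of total degree at least $p$. Set $\Q^p=\OO\otimes_\A\LL^p$. The commuting operators
\[\nabla_i=\partial_{z_i}+L_{-1}^{(i)}\]
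satisfy $[\nabla_i,b[f]]=b[\partial_{z_i}f]$, and so act on $\LL^p$ and $\Q^p$.

A {\it block of order $p$} at $z$ is a linear form on the fibre of $\Q^p$. A {\it flat block} is a multivalued holomorphic family $\psi(z)$ of blocks such that $\partial_{z_i}\psi=\psi\circ L^{(i)}_{-1}$. Branches are specified on the real configurations $z_1>\cdots>z_n$. We denote the space of flat blocks by $\B^p=\B^p(M_1,\ldots,M_n)$. A flat block is determined by its restriction to $z_n=0$.

The same definitions, applied to $V_x$, the modules $(M_i)_x$ and the operator $L_{-1}=T+P$, give $\LL^p_x$, $\Q^p_x$ and $\B^p_x$.

For example, let $V$ be the affine vertex algebra of level $k$, $M_1,M_2$ Weyl modules, and $x\in\h$. Blocks of order $1$ are then linear forms on the tensor product of the top spaces, and their equation is the transpose of (1.1), with $\mathsf h=(k+h^\vee)^{-1}$ and $\mu=\mathsf hx$.

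\subsection{Finiteness and decay} % 3.2
Let $I_i\subset\A$ be the ideal generated by the $z_{ij}^{-1}$, $j\neq i$, and $I=\sum_iI_i$.

\begin{lemma}
The following holds for $\LL^p$, and likewise for $\LL^p_x$.
\begin{enumerate}
\item $\LL^p$ is a finitely generated $\A$--module.
\item If the $i$th factor of $\xi\in\M$ lies in $K^mM_i$, with $m\geq p$, then $\xi\in I_i^e\LL^p$ for an integer $e>(m-p)/2$.
\end{enumerate}
\end{lemma}
\begin{pf}
(2) Write $b^{(i)}_{(-k)}=b[(w-z_i)^{-k}]-Z$. The operator $Z$ acts on the other factors, and has coefficients in $I_i^k$. Substitute this in a monomial from left to right, moving each $Z$ past the remaining operators on $M_i$. The terms in which the operators $b[\cdot]$ have total degree at least $p$ vanish. In the others, the operators $Z$ account for a degree greater than $m-p$.

(1) This is Nahm's argument \cite{N}. Let $B=\bigotimes B_i$, where $B_i$ is a graded complement of $C_1(M_i)$. If $b$ is homogeneous of positive weight, then
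\[(b-x(b)\vac)[(w-z_i)^{-1}]=b^{(i)}_{(-1)}-x(b)-\sum_{j\neq i}\sum_{k\geq0}z_{ij}^{-k-1}b^{(j)}_{(k)}\tag{3.1}\]
The first term on the right has larger $L_0$--weight than the others. By induction on the weight, $\A\otimes\M$ is the sum of $\A\otimes B$ and the images of the $b[(w-z_i)^{-1}]$, $b\in\mm$. Iterating this $p$ times proves the claim, since only the class of $b$ modulo $K^pV$ matters.

The module $\LL^p_x$ is graded by the $D$--weight, if $z_{ij}^{-1}$ is given weight $1$. Its weights have real part bounded below, and $\LL^p_x/I\LL^p_x$ is finite--dimensional by (2). It is therefore finitely generated too.
\end{pf}

Thus $\Q^p$ and $\Q^p_x$ are vector bundles with flat connections. Fix finitely many vectors in $\M$ generating $\LL^p$, and let $\|\psi\|$ be the largest absolute value of a block $\psi$ on them. Set
\[\rho_i=\min_{j\neq i}|z_{ij}|,\qquad\rho=\min_i\rho_i,\qquad|z|=\max_i|z_i|\]
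For $\rho\geq1$, we have $|\psi(\xi)|\leq C_\xi\|\psi\|$ for every $\xi$. If $\xi$ is as in (2), then
\[|\psi(\xi)|\leq C_\xi\,\rho_i^{-e}\|\psi\|\tag{3.2}\]
Let $E=\bigotimes E_i$, where $E_i$ is a complement of $K^pM_i$. By (3.2), $\|\psi\|\leq C\|\psi|_E\|+C\rho^{-1}\|\psi\|$. Hence $\|\psi\|$ and $\|\psi|_E\|$ are comparable for large $\rho$. The same remarks apply to $\Q^p_x$.

\subsection{The formal isomorphism} % 3.3

\begin{prop}
The inclusions $M_i\subset\wh M_i\supset(M_i)_x$ induce an isomorphism of the $I$--adic completions of $\LL^p$ and $\LL^p_x$, which commutes with the $\nabla_i$.
\end{prop}
\begin{pf}
Fix $e$, and take $m$ large. By Lemma 3.2, both $\LL^p/I^e\LL^p$ and $\LL^p_x/I^e\LL^p_x$ are quotients of the finite--dimensional space $\A/I^e\otimes\bigotimes_i\wh M_i/K^m\wh M_i$. Modulo $I^e$, each $b[f]$ involves finitely many modes of $b$. The image of a relation $b^1[f_1]\cdots b^r[f_r]\xi$ in this space is therefore a locally constant function of the $b^j\in K^{q_j}\wh V$ and of the factors of $\xi$. By density, the two sets of relations have the same image. Compatibility with the $\nabla_i$ holds since $L_{-1}$ is continuous.
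\end{pf}

Say that $\xi=\bigotimes\xi_i\in\M$ and $\eta=\bigotimes\eta_i\in\bigotimes(M_i)_x$ are {\it $N$--close} if $\xi_i-\eta_i\in K^N\wh M_i$ for all $i$. The proposition has the following quantitative form. Fix finitely many $\eta_\alpha$, and let $\eta^N_\alpha\in\M$ be $N$--close to them. If $\sum h_\alpha\eta_\alpha$ vanishes in the fibre of $\Q^p_x$ at a point $z$ with $\rho\geq1$, then any block $\psi$ of order $p$ at $z$ satisfies
\[\Bigl|\sum h_\alpha\psi(\eta^N_\alpha)\Bigr|\leq C_N\,|z|^a\rho^{-e(N)}\,\|\psi\|\max|h_\alpha|\tag{3.3}\]
where $a$ is independent of $N$, and $e(N)\to\infty$. Indeed, the relations among the $\eta_\alpha$ form a direct summand of a free $\OO$--module, so it suffices to treat the finitely many columns of a projector onto it. Each of these becomes a relation in $\LL^p_x$ after multiplication by a fixed power of $\prod z_{ij}^{-1}$, and its approximation then lies in $I^{e(N)}\LL^p$.

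\subsection{Solutions at $z=0$} % 3.4
Let $M^\vee_p=(M/K^pM)^*$. The union $M^\vee$ of these spaces is the graded dual of $M_x$. Modes act on it on the right. For a rational function $f$, let $\sum_kf_kw^k$ be its expansion at $\infty$.

\begin{prop}\hfill
\begin{enumerate}
\item For $\varphi\in(M\boxtimes N)^\vee_p$, the series $\psi_\varphi(z,0)(m\otimes n)=\langle\varphi,\Y(m,z)n\rangle$ converges, and $\varphi\mapsto\psi_\varphi$ is an isomorphism onto $\B^p(M,N)$. Moreover,
\[\psi_\varphi(z,0)\circ v[f]=\sum_kf_k\,\psi_{\varphi v_{(k)}}(z,0)\tag{3.4}\]
\item For $n=2$, the operators $b[f]$ with $q=1$ suffice to define blocks of order $p$.
\item For $\varphi\in(M_1\boxtimes(M_2\boxtimes M_3))^\vee_p$, the product in Theorem 2.1 defines a flat block $\Psi_\varphi\in\B^p(M_1,M_2,M_3)$, and $\varphi\mapsto\Psi_\varphi$ is injective. If $\Y(m,z)=\sum z^r(\log z)^l\Y_{r,l}(m)$, then, for $|z_1|>|z_2|$,
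\[\Psi_\varphi(z_1,z_2,0)(\xi)=\sum_{r,l}z_2^r(\log z_2)^l\,\psi_\varphi(z_1,0)\bigl(\xi_1\otimes\Y_{r,l}(\xi_2)\xi_3\bigr)\tag{3.5}\]
The same holds for the iterate, and the two flat blocks agree under the associativity constraint.
\end{enumerate}
\end{prop}
\begin{pf}
{\it A Fuchsian system.} Fix $z$ with $z_n=0$. Let $F$ be a finite--dimensional space with right operators $b_{(-k)}$, $k\geq1$, which vanish for large $k$. Suppose that a family $Y(t)$ of linear forms on $F\otimes\M$ satisfies
\[\begin{aligned}
Y(t)(\varphi\otimes b[f]\xi)&=\sum_{k\geq1}f_{-k}\,t^{\wgt b+k-1}\,Y(t)(\varphi b_{(-k)}\otimes\xi)\\
t\partial_tY(t)(\varphi\otimes\xi)&=Y(t)(\varphi\otimes\omega[w]\xi)
\end{aligned}\tag{3.6}\]
for homogeneous $b$ and $f(\infty)=0$. As in the proof of Lemma 3.2, the first equation expresses all values of $Y$ through its restriction to $F\otimes B$, with coefficients which are polynomial in $t$ and regular in $z$. The second is then a Fuchsian system with no finite singularity other than $t=0$. So its solutions are series in $t^r(\log t)^l$, and formal solutions of this form converge for all $t\neq0$. The convergence is locally uniform in $z$ if the coefficients are holomorphic in $z$.

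{\it Convergence.} Take for $F$ the space containing $\varphi$, and insert $t^{L_0}$ between $\varphi$ and the intertwining operators. The coefficient of each $t^r(\log t)^l$ involves one $L_0$--homogeneous component of $\varphi$, so it converges by Theorem 2.1. The Jacobi identity gives (3.6). Setting $t=1$ gives convergence, and (3.4) together with its analogue on three points. By Lemma 2.2, the sums are flat blocks of order $p$.

The identity (3.5) and associativity hold for each homogeneous component of $\varphi$, and they pass to the sum. For (3.5), note that $r$ lies in finitely many cosets of $\mathbb Z$ and $l$ is bounded, so that the coefficients in $z_2$ are given by integrals over a compact arc. Injectivity holds since the coefficients of $\Y$ span.

{\it Linear forms on $M\otimes N$.} Let $n=2$. Let $\cS$ be the space of linear forms $\lambda$ such that, for each $v$, $\lambda\circ v[f]=0$ when $f$ vanishes to a sufficiently high order at $\infty$. This is the compatibility condition of \cite{HLZ}. By \cite[Thm.~5.48]{HLZ} (see also \cite{GZ}), the operators $\lambda v_{(k)}=\lambda\circ v[w^k]$ make $\cS$ a weak right $V$--module.

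Let $\cS_p\subset\cS$ be the subspace killed by the monomials of degree at least $p$. The computation in Lemma 2.2 gives $\cS_p\,v_{(k)}\subset\cS_{p-q+2k+2}$ for $v\in K^qV$. So $\bigcup_p\cS_p$ is a submodule, and $\cS_p$ is the space of blocks of order $p$. This proves (2).

Apply this at the vertex of $X$, where $\mm=V_{>0}$, and call the resulting spaces $\cS_p^0$. They are finite--dimensional by Lemma 3.2, and stable under $L_0$. The weights of $\cS^0_{p+1}/\cS^0_p$ have real part at least $p/2-C$, since each factor $b_{(-k)}$ changes the weight by at least $k$. Hence $\bigcup_p\cS^0_p$ is the graded dual of a module in $\C(V)$, and evaluation is an intertwining map into that module. By universality, every element of $\bigcup_p\cS^0_p$ is of the form $\langle\varphi,\Y(\cdot,z)\cdot\rangle$, with $\varphi$ in the graded dual of $M\boxtimes N$.

{\it Surjectivity.} Take $F=\B^p(M,N)$, on which $b_{(-k)}$ acts by composition with $b[w^{-k}]$. The family $Y(t)(\psi\otimes\xi)=\psi(t,0)(t^{L_0}\xi)$ satisfies (3.6) at $z=(1,0)$. Let $\lambda_r(\psi)$ be the coefficient of $t^r(\log t)^0$ in $Y(t)(\psi\otimes\cdot)$.

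Since $\operatorname{Re}r$ is bounded below, (3.6) shows that $\lambda_r(\psi)$ lies in $\bigcup_{p'}\cS^0_{p'}$ and has weight $r$. It therefore comes from a linear form $\varphi_r(\psi)$ on the weight $r$ subspace of $M\boxtimes N$. By (3.6) again, $\varphi(\psi)=\sum_r\varphi_r(\psi)$ satisfies $\varphi(\psi)b_{(-k)}=\varphi(\psi b_{(-k)})$. So $\varphi(\psi)$ kills $K^p(M\boxtimes N)$, and $\psi=\psi_{\varphi(\psi)}$.
\end{pf}

\section{The Stokes twist}

\subsection{Sectors} % 4.1
Let $\Gamma$ be a finite set containing the eigenvalues of $P$ on the modules under consideration. Choose $\varepsilon>0$ so small that, for $c,c'\in\Gamma$, we have $c>c'$ if and only if $\operatorname{Im}(e^{\iota\varepsilon}(c-c'))>0$. For a small $\delta>0$, set
\[\Sigma=\{|\arg z-\varepsilon|\leq\pi/2-\delta\}\qquad\text{and}\qquad\Sigma^+=\{|\arg z-\varepsilon|\leq\pi/2+\delta\}\]
If $c\neq c'$, the function $\operatorname{Re}((c-c')z)$ has opposite signs on the two edges of $\Sigma$. We shall use the classical summation theorem in the following form \cite[Ch.~7]{PS}.

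\begin{thm}
A formal isomorphism between a meromorphic connection at $z=\infty$ and a direct sum of regular singular connections twisted by $e^{cz}$, $c\in\Gamma$, is the asymptotic expansion of a unique analytic isomorphism over $\Sigma^+$.
\end{thm}

We say that the solutions corresponding to the summand $c$ have {\it type} $c$. They are exactly those for which $e^{-cz}\psi$ has at most polynomial growth on $\Sigma$.

Let $\mathcal U$ be the set of configurations with $z_i-z_{i+1}\in\Sigma$ for all $i$, and $\rho\geq\rho_0$. The constant $\rho_0$ will be increased as needed. For $n=3$, convexity of $\Sigma$ shows that $|z_{13}|$ is comparable to $|z_{12}|+|z_{23}|$ on $\mathcal U$.

\subsection{The model connection} % 4.2
The operators $P^{(i)}$ are commuting horizontal endomorphisms of $\Q^p_x$. Let $\Q^p_x[\mathbf c]$, $\mathbf c=(c_1,\ldots,c_n)$, be their joint generalised eigenspaces, and write $\mathbf c\cdot z=\sum c_iz_i$.

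\begin{lemma}
Fix $z_*\in\mathcal U$. There are $a,C$ such that any $\chi\in\B^p_x$ supported on $\Q^p_x[\mathbf c]$ satisfies
\[C^{-1}|z|^{-a}\|\chi(z_*)\|\leq\|e^{-\mathbf c\cdot z}\chi(z)\|\leq C|z|^a\|\chi(z_*)\|\]
on $\mathcal U$. If $n=2$, each value of $\chi(z,0)$ is a finite sum of terms $e^{c_1z}z^r(\log z)^l$.
\end{lemma}
\begin{pf}
Set $\chi^0=\chi\circ\exp(-\sum z_iP^{(i)})$, so that $\partial_{z_i}\chi^0=\chi^0\circ T^{(i)}$. Choose generators $\eta_\beta$ of $\LL^p_x$ of weights $r_\beta$. Then $T^{(i)}\eta_\alpha=\sum g_{\alpha\beta}\eta_\beta$, where $g_{\alpha\beta}\in\A$ is homogeneous of degree $r_\alpha+1-r_\beta$. For $n=2$, the functions $z^{r_\beta}\chi^0(z,0)(\eta_\beta)$ therefore satisfy an Euler system, which gives the last claim.

In general, the vector $y=(\rho^{\operatorname{Re}r_\beta}\chi^0(\eta_\beta))$ satisfies $\|dy\|\leq C\|y\|\,|dz|/\rho$. Any point of $\mathcal U$ with $z_n=0$ is reached from a compact set by a path on which $\int|dz|/\rho=O(\log|z|)$: rescale a configuration whose consecutive distances are equal, and then shrink one of them. Gronwall's inequality gives both bounds when $z_n=0$.

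Finally, $\sum T^{(i)}$ is a horizontal endomorphism of weight $1$. The coefficients of its characteristic polynomial are both constant and homogeneous, so it is nilpotent. Translations therefore act polynomially on $\chi^0$.
\end{pf}

\subsection{Solutions at $z=\infty$} % 4.3
Let $n=2$ and $z_2=0$. By Proposition 3.3 and Lemma 4.2, Theorem 4.1 applies, and gives an isomorphism
\[j:\B^p(M,N)\longrightarrow\B^p_x(M,N)\]
If $\psi$ has type $c$, then $j\psi$ is supported on $M_x[c]\otimes N_x$, and is characterised by
\[e^{-cz}\psi(z,0)(\xi)\sim\sum_re^{-cz}(j\psi)(z,0)(\xi_r)\tag{4.1}\]
on $\Sigma^+$. Here $\sum_r\xi_r$ is the weight decomposition of $\xi\in M\otimes N$ in $\wh M\,\wh\otimes\,\wh N$.

It follows that $j$ is natural in $M,N$, compatible with increasing $p$, and independent of small $\varepsilon$. It commutes with $L_{-1}^{(1)}+L_{-1}^{(2)}$, which generates translations. In particular, the same $j$ is obtained by fixing $z_1$ and moving $z_2$.

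\subsection{The intertwining operator} % 4.4
For $\varphi\in(M\boxtimes N)^\vee$, $m\in M_x$ and $n\in N_x$, set
\[\langle\varphi,\Y_x(m,z)n\rangle=(j\psi_\varphi)(z,0)(e^{-zP}m\otimes n)\]

\begin{prop}
$\Y_x$ is a universal intertwining operator. It is compatible with the unit constraints.
\end{prop}
\begin{pf}
Let $f=w^k(w-z)^l$, with $k,l\in\mathbb Z$, and suppose that $\psi_\varphi$ has type $c$. By (3.4), so do the blocks $\psi_{\varphi v_{(i)}}$. Expanding (3.4) at infinity gives
\[(j\psi_\varphi)(z,0)(v[f]\xi)=\sum_if_i\,(j\psi_{\varphi v_{(i)}})(z,0)(\xi)\]
as an identity of formal series, for $v\in V$ and $\xi\in M\otimes N$. Both sides are continuous in $v$ and $\xi$, by Lemmas 2.2 and 3.2. The identity therefore holds for $v\in V_x$ and $\xi\in M_x\otimes N_x$, where both sides are finite sums. This is the Jacobi identity for $\Y_x$.

Flatness gives $\partial_z\Y_x(m,z)=\Y_x(Tm,z)$. Taking $v=\omega_x$ and $f=w$ shows that $\langle\varphi,\Y_x(m,z)n\rangle$ lies in $z^{\wgt\varphi-\wgt m-\wgt n}\IC[\log z]$ for homogeneous arguments. Hence $\Y_x$ is an intertwining operator.

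Let $\Y'$ be an intertwining operator into $W\in\C(V_x)$. An element $w'$ of the graded dual $W'$ kills some $K^pW$, so $\langle w',\Y'(e^{zP}m,z)n\rangle$ defines an element of $\B^p_x(M,N)$. By Proposition 3.4, it equals $j\psi_\varphi$ for a unique $\varphi$. The map $w'\mapsto\varphi$ is $V_x$--linear by the Jacobi identity. Its transpose is the unique morphism $g:(M\boxtimes N)_x\to W$ with $\Y'=g\circ\Y_x$.

If $M=V$ or $N=V$, the block $\psi_\varphi$ is $\langle\varphi,Y(v,z)n\rangle$ or $\langle\varphi,e^{zL_{-1}}Y(v,-z)m\rangle$. By (4.1), $j\psi_\varphi$ is given by the same formula, which proves the last claim.
\end{pf}

This proves part (1) of Theorem 1.3, and the assertion on units.

\subsection{The braiding as a Stokes matrix} % 4.5
We now prove part (3). The braiding $\sigma^x$ is defined by (2.1), with $\Y_x$ and $T$ in place of $\Y$ and $L_{-1}$. Let $\tau$ be the operation taking a flat block on $(N,M)$ to one on $(M,N)$, by exchanging the points through the angle $\pi$. Then
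\[\tau\psi_\varphi=\psi_{\varphi\sigma}\qquad\text{and}\qquad\tau j\psi_\varphi=j\psi_{\varphi\sigma^x}\]
The transpose of $S=(\sigma^x)^{-1}\sigma$ thus corresponds to $j\tau j^{-1}\tau^{-1}$. It compares the sums of one formal isomorphism in two opposite half--planes, and so is a Stokes matrix.

Let $\chi$ be supported on $N_x[c']\otimes M_x[c]$, and $\psi=j^{-1}\chi$. If $\arg z=\varepsilon-\pi/2$, both $z$ and $e^{\pi\iota}z$ lie in $\Sigma^+$. On that ray, $\tau\psi$ is therefore asymptotic to $\tau\chi$, and $|e^{c''z}|$ increases with $c''\in\Gamma$. By Lemma 4.2, $\tau\psi$ has no component of type greater than $c$, and $j$ maps its component of type $c$ to $\tau\chi$.

So the transpose of $S-1$ strictly lowers the eigenvalue of $P^{(1)}$. The operator $S$ commutes with $P$, which is the zero mode of an element of $V_x$ and hence acts on $M_x\boxtimes N_x$ as $P^{(1)}+P^{(2)}$. This proves (3).

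\section{Associativity}

Fix $M_1,M_2,M_3$ and $p$, and write $M_{23}=M_2\boxtimes M_3$. The statements in 5.2 and 5.3 concern $z_1\to\infty$. Each has a mirror image for $z_3\to-\infty$, with the same proof, in which $M_1\boxtimes M_2$ and the iterate replace $M_{23}$ and the product.

\subsection{A dichotomy estimate} % 5.1

\begin{lemma}
Let $\Lambda$ be a matrix with eigenvalues in $\Gamma$, and $c\in\Gamma$. There is a constant $C$ with the following property. If a holomorphic row vector $y(s)$ on $s_0+\Sigma$ satisfies $\|y'-y\Lambda\|\leq\theta\|y\|$, and $e^{-cs}y$ has at most polynomial growth, then $y(s_0)$ lies within $C\theta\|y(s_0)\|$ of the generalised $c$--eigenspace of $\Lambda$.
\end{lemma}
\begin{pf}
Restrict $e^{-cs}y$ to an edge of $s_0+\Sigma$. Let $y_+$ be the norm of its component in the sum of the generalised eigenspaces for which $e^{(c'-c)s}$ grows, and $y_-$ the norm of the remaining component. For suitable Hermitian norms, and $\theta'$ a constant multiple of $\theta$, there is a $\gamma>0$ with
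\[y_+'\geq\gamma y_+-\theta'(y_++y_-)\qquad\text{and}\qquad y_-'\leq\tfrac\gamma4y_-+\theta'(y_++y_-)\]
We may assume that $k=8\theta'/\gamma\leq1$. Then $(y_+-ky_-)'\geq\frac\gamma2(y_+-ky_-)$, and polynomial growth forces $y_+\leq ky_-$ at $s_0$. Each $c'\neq c$ contributes to $y_+$ for one of the two edges.
\end{pf}

\subsection{Moving one point} % 5.2
Fix $v\neq0$, and let $z=(s,v,0)$. Proposition 3.4 defines $\Y(\xi_2,v)\xi_3$ as an element of $\wh M_{23}$.

\begin{prop}
The map $\xi\mapsto\xi_1\otimes\Y(\xi_2,v)\xi_3$ induces a formal isomorphism of connections at $s=\infty$ from $\Q^p(M_1,M_2,M_3)$ to $\Q^p_x(M_1,M_{23})$.
\end{prop}
\begin{pf}
By Proposition 3.4, the map $M_2\otimes M_3\to\wh M_{23}/K^m\wh M_{23}$ is onto, and its kernel is spanned by the images of two--point products of degree at least $m$ with $q=1$. A two--point operator $b[f]$ with $k$ factors differs from the three--point one by an operator on $M_1$ which is $O(s^{-k})$. The proof of Lemma 3.2 (2) therefore applies to the pair $M_2\otimes M_3$, regarded as one factor.

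As in 3.3, it follows that $\IC[[s^{-1}]]\otimes_\A\LL^p$ is the quotient of $(\wh M_1\wh\otimes\wh M_{23})[[s^{-1}]]$ by the closed span of the three--point relations. By (3.4), $b[f]$ acts on $\wh M_{23}$ through the Laurent expansion of $f$ in $|v|<|w|<|s|$. Substituting $\sum_kv^kw^{-k-1}$ for $(w-v)^{-1}$ shows that the relations with poles at $s$ and $0$ only have the same closed span. These define the completion of $\LL^p_x(M_1,M_{23})$.
\end{pf}

Comparing ranks, we see that every element of $\B^p(M_1,M_2,M_3)$ is of the form $\Psi_\varphi$. Moreover, Theorem 4.1 decomposes this space according to the type in $s$, which we call the {\it left type}. It is independent of $v$ by Gronwall's inequality, since the equation in $v$ has bounded coefficients as $s\to\infty$. The {\it right type} is defined similarly, by the growth of $e^{-cz_3}\Psi$ as $z_{23}\to\infty$ in $\Sigma$ with $z_1,z_2$ fixed.

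\subsection{Uniform expansions} % 5.3

\begin{prop}
Let $\Psi=\Psi_\varphi$ have left type $c$. There is a $d_0\geq2$ such that the following holds, with $\nu(v)=\|e^{-cs_0}\Psi(s_0,v,0)\|$ and $s_0=|v|^{d_0}$.
\begin{enumerate}
\item Each $e^{-cs}\Psi(s,v,0)(\xi)$ has an asymptotic expansion $\sum f_{r,l}(v)s^{-r}(\log s)^l$. For any $n$, there are $C,d$ such that, for large $|v|$ and real $s\geq|v|^d$,
\[\Bigl|e^{-cs}\Psi(s,v,0)(\xi)-\sum_{\operatorname{Re}r\leq n}f_{r,l}(v)s^{-r}(\log s)^l\Bigr|\leq C|v|^ds^{-n}\nu(v)\]
and the finitely many $f_{r,l}$ in this sum are bounded by $C|v|^d\nu(v)$.
\item The block $\psi_\varphi\in\B^p(M_1,M_{23})$ has type $c$. Define continuous bilinear forms $\lambda_{r,l}$ on $\wh M_1\times\wh M_{23}$ by
\[e^{-cs}(j\psi_\varphi)(s,0)=\sum\lambda_{r,l}\,s^{-r}(\log s)^l\]
Then $f_{r,l}(v)=\lambda_{r,l}(\xi_1,\Y(\xi_2,v)\xi_3)$.
\end{enumerate}
\end{prop}
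\begin{pf}
(1) Put the connection in $s$ in Hukuhara--Turrittin normal form over a finite extension of $\IC(v)$ \cite[Ch.~3]{PS}. This form specialises at all but countably many $v$. By Proposition 5.2, its exponential factors are among the $e^{c's}$, $c'\in\Gamma$. Its exponents are algebraic functions of $v$ with values in a countable set, and hence are constant. We may thus take it to be $\Lambda+A/s$, with constant commuting matrices and $\Lambda$ diagonal.

Truncate the formal gauge transformation at a high order $n'$. For large $|v|$ and $|s|\geq|v|^d$, this gives a frame of $\Q^p$ in which $\Psi$ is a row vector $y$ satisfying
\[y'=y\left(\Lambda+A/s+O(|v|^d|s|^{a-n'})\right)\]
Here and below, $d$ may depend on $n'$ but $a$ does not. The change of frame and its inverse are $O(|v|^d|s|^a)$, and the coordinates of $\xi$ agree with their formal counterparts up to $O(|v|^d|s|^{a-n'})$. These bounds hold because the functions involved are rational in a root of $s$, with coefficients algebraic in $v$.

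By Lemma 5.1, $\|y\|\leq2\|y_c\|$, where $y_c$ is the component on which $\Lambda=c$. Thus $e^{-cs}y_cs^{-A}$ has a relative derivative of size $O(|v|^d|s|^{a-n'})$. After increasing $d$, it converges to a vector $y_\infty(v)$ of comparable norm, which is independent of large $n'$. For $c'\neq c$, integrate the equation for $y_{c'}$ from infinity, along the edge direction in which $e^{(c'-c)s}$ grows. Altogether,
\[e^{-cs}y=y_\infty(v)s^A+O(|v|^d|s|^{a-n'})\|y_\infty(v)\|\]
One fixed value of $n'$ determines $d_0$, and bounds $\|y_\infty(v)\|$ by a power of $|v|$ times $\nu(v)$. Larger values give (1).

(2) The expansion in (1) is uniform for $v$ on a compact arc of a large circle. It therefore commutes with extracting the coefficients of (3.5) in $v$. These coefficients are the values of $\psi_\varphi$ on a spanning set, so $\psi_\varphi$ has type $c$; the polynomial bound on $\Sigma$ is uniform on the arc by 5.2. By (4.1), $f_{r,l}(v)$ and $\lambda_{r,l}(\xi_1,\Y(\xi_2,v)\xi_3)$ have the same coefficients in $v$.
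\end{pf}

\subsection{Pure blocks} % 5.4
Call a flat block {\it pure of type} $\mathbf c=(c_1,c_2,c_3)$ if it has left type $c_1$ and right type $c_3$, and is a generalised eigenvector of $\sum L^{(i)}_{-1}$ with eigenvalue $c_1+c_2+c_3$. Identify the space $E$ of 3.2 with $\bigotimes M_i/K^pM_i$, and let $E[\mathbf c]$ be the joint generalised eigenspace of the $L^{(i)}_{-1}$.

\begin{prop}
Pure blocks span $\B^p(M_1,M_2,M_3)$. If $\Psi$ is pure of type $\mathbf c$, then $\|\Psi(z)\|\leq C\|\Psi(z)|_{E[\mathbf c]}\|$ on $\mathcal U$.
\end{prop}
\begin{pf}
By (3.2), $y=\Psi|_E$ satisfies $\partial_{z_i}y=yL^{(i)}_{-1}+O(\rho^{-1})\|y\|$ on $\mathcal U$. If $\Psi$ has left type $c_1$, Lemma 5.1 shows that $y$ lies within $O(\rho^{-1})\|y\|$ of the generalised $c_1$--eigenspace of $L^{(1)}_{-1}$, uniformly on $\mathcal U$.

The components $\Psi^c$ of any $\Psi$ according to left type therefore satisfy $\|\Psi^c(z)\|\leq C\|\Psi(z)\|$ on $\mathcal U$. Hence, if $\Psi$ has right type $c_3$, so does each $\Psi^c$. Both decompositions are preserved by $\sum L^{(i)}_{-1}$, which proves the first claim.

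If $\Psi$ is pure, $y$ is likewise close to the generalised $c_3$--eigenspace of $L^{(3)}_{-1}$. By (3.2), it is also close to the generalised eigenspace of $\sum L^{(i)}_{-1}$ for $c_1+c_2+c_3$. This gives the second claim.
\end{pf}

\subsection{The intermediate region} % 5.5
For $L>1$, let $\mathcal U_L\subset\mathcal U$ be given by $|z|\leq\rho^L$. Fix a pure block $\Psi$ of type $\mathbf c$. A tilde will denote multiplication by $e^{-\mathbf c\cdot z}$.

\begin{prop}
There are a constant $a$, and $\chi\in\B^p_x(M_1,M_2,M_3)$ supported on $\Q^p_x[\mathbf c]$, such that the following holds for every $L$.
\begin{enumerate}
\item $\|\wt\Psi(z)\|=O(|z|^a)$ on $\mathcal U_L$.
\item Given $\xi$ and $n$, we have $\wt\Psi(z)(\xi)-\wt\chi(z)(\eta)=O(|z|^{-n})$ on the real points of $\mathcal U_L$, whenever $\eta$ is $N$--close to $\xi$ with $N$ large enough.
\end{enumerate}
\end{prop}
\begin{pf}
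The letter $a$ will denote constants independent of $L$ and $N$. Choose decomposable generators $\eta_\beta$ of $\LL^p_x$, each in a joint generalised eigenspace of the $P^{(i)}$, which include lifts of a basis of $E[\mathbf c]$.

Let $\zeta_k$ be a basis of horizontal sections of $\Q^p_x[\mathbf c]$. An algebraic splitting of the surjection $\bigoplus_\beta\OO\eta_\beta\to\Q^p_x$ gives expressions $\zeta_k=\sum_\beta\zeta_{k\beta}(z)\eta_\beta$. By Lemma 4.2, the $\zeta_{k\beta}$ and their first derivatives are $O(|z|^a|e^{-\mathbf c\cdot z}|)$. Set
\[g_k(z)=\sum_\beta\zeta_{k\beta}(z)\,\Psi(z)(\eta^N_\beta)\]
Apply (3.3) to the relations $\nabla_i\zeta_k=0$. Since $\Psi$ is flat, this gives
\[\partial_{z_i}g=O(|z|^a\rho^{-e(N)})\,\|\wt\Psi\|\tag{5.1}\]
If $\eta_\beta$ lies in $\Q^p_x[\mathbf c]$, then $\eta_\beta=\sum_kh_{\beta k}\zeta_k$, where $\wt h_{\beta k}=O(|z|^a)$ by Lemma 4.2. By (3.3) again,
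\[\wt\Psi(\eta^N_\beta)=\sum_k\wt h_{\beta k}\,g_k+O(|z|^a\rho^{-e(N)})\,\|\wt\Psi\|\tag{5.2}\]

Fix $L$, and take $N$ large. By Proposition 5.4, (3.2) and (5.2), we have $\|\wt\Psi\|\leq C|z|^a\|g\|$ on $\mathcal U_{L+1}$ for large $\rho$. Then (5.1) gives $\|dg\|\leq C|z|^{-n'}\|g\|\,|dz|$ there, where $n'\to\infty$ with $N$.

A point of $\mathcal U_L$ is joined to the ray $\{(2t,t,0):t>0\}$ by a path in $\mathcal U_{L+1}$ of length $O(|z|)$, on which $\rho$ decreases by at most a constant factor. Integrating along such paths and along the ray shows that $g$ has a limit as $z\to\infty$ in $\mathcal U_L$. The error is smaller than any given power of $|z|$ once $N$ is large. This proves (1). By (1) and (3.2), the limit is independent of $N$ and $L$. Define $\chi$ by $\chi(\zeta_k)=\lim g_k$.

By (5.2), $\wt\Psi(\eta^N_\beta)-\wt\chi(\eta_\beta)=O(|z|^{-n})$ for large $N$, if $\eta_\beta$ lies in $\Q^p_x[\mathbf c]$. For any other $\eta_\beta$, there is an $i$ such that $L_{-1}-c_i$ is invertible on the summand of $\wh M_i$ containing its $i$th factor. For each $k$, $\eta_\beta$ is then arbitrarily close to vectors $(L^{(i)}_{-1}-c_i)^k\xi'$, with $\xi'\in\M$. At real points, (1) and Cauchy's estimates on discs of radius proportional to $\rho$ give
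\[\wt\Psi\bigl((L^{(i)}_{-1}-c_i)^k\xi'\bigr)=\partial_{z_i}^k\wt\Psi(\xi')=O(|z|^a\rho^{-k})\]
So $\wt\Psi(\eta^N_\beta)-\wt\chi(\eta_\beta)=O(|z|^{-n})$ for all $\beta$.

Any $\eta$ is an $\A$--linear combination of the $\eta_\beta$ in $\LL^p_x$. By (3.3), it follows that $\wt\Psi(\eta^{N'})-\wt\chi(\eta)=O(|z|^{-n})$ for large $N'$. If $\eta$ is close enough to $\xi$, then $\wt\Psi(\xi-\eta^{N'})=O(|z|^{-n})$ by (1) and (3.2). This proves (2).
\end{pf}

\subsection{Matching} % 5.6
Write $\Psi=\Psi_\varphi$, and consider the series
\[\chi'(s,v,0)(\eta)=\langle\varphi,\Y_x(e^{sP}\eta_1,s)\,\Y_x(e^{vP}\eta_2,v)\,\eta_3\rangle\]
By the Jacobi identity, it formally satisfies the relations and the differential equations of $\B^p_x$. Remove the exponentials, and multiply the values on homogeneous generators $\eta_\beta$ by $v^{r_\beta}$, as in 4.2. The equation in $v$ then becomes Fuchsian at $0$, with coefficients polynomial in $v/s$ and $v/(s-v)$. So the series converges for $|s|>|v|>0$, and defines an element $\chi'\in\B^p_x$. The iterates of $\Y_x$ converge for the same reason.

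\begin{prop}
$\chi'=\chi$.
\end{prop}
\begin{pf}
By Proposition 5.5 (1), $|e^{-c_2v}|\,\nu(v)$ has at most polynomial growth on $\Sigma$. By Proposition 5.3, the two--point blocks
\[\xi_2\otimes\xi_3\longmapsto\lambda_{r,l}(\xi_1,\Y(\xi_2,v)\xi_3)=f_{r,l}(v)\]
therefore have type $c_2$. It follows that $\chi'$ is supported where $P^{(1)},P^{(2)}$ have eigenvalues $c_1,c_2$. By (4.1) and the definition of $\Y_x$, it also follows that
\[e^{-c_2v}\left(f_{r,l}(v)-\lambda_{r,l}(\eta_1,\Y_x(e^{vP}\eta_2,v)\eta_3)\right)=O(v^{-k})\tag{5.3}\]
for any given $k$, if $\eta$ is close enough to $\xi$.

The second terms in (5.3) are the coefficients of the expansion of $\wt\chi'(\eta)$ in $s$. By homogeneity, each $\wt\chi'(\eta_\beta)$ is a finite sum of powers and logarithms of $s$ and $v$, multiplied by power series in $v/s$ which converge in the unit disc. Any $\eta$ is a combination of the $\eta_\beta$ with coefficients polynomial in $v^{-1},s^{-1},(s-v)^{-1}$. Hence, for $s\geq2v$, the terms of $\wt\chi'(\eta)$ with $\operatorname{Re}r>n$ sum to $O(v^ds^{-n})$, where $d$ depends on $n$ but {\it not on $\eta$}.

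Suppose that $\chi\neq\chi'$. By Lemma 4.2, there are $a$ and $C>0$ such that $\|\wt\chi-\wt\chi'\|\geq Cs^{-a}$ for large real $v$ and $s\geq2v$. We now make four choices, in this order.
\begin{itemize}
\item Let $\xi$ run over a basis of $E$, and fix $n>a+1$.
\item Take $d$ so large that the remainders of $\wt\Psi(\xi)$ and $\wt\chi'(\eta)$ after order $n$ are both $O(v^ds^{-n})$ for $s\geq v^d$. For $\wt\Psi$, this is Proposition 5.3.
\item Take $L>d$, and restrict to the curve $s=v^L$.
\item Take $\eta$ so close to $\xi$ that, on this curve, the error in Proposition 5.5 (2) and the contributions of (5.3) for $\operatorname{Re}r\leq n$ are $O(s^{-n})$.
\end{itemize}
Comparing both $\chi$ and $\chi'$ with $\Psi$ gives $\wt\chi(\eta)-\wt\chi'(\eta)=O(v^ds^{-n})=O(s^{1-n})$. The vectors $\eta$ lift a basis of $\bigotimes M_i/K^pM_i$, so they control the norm by 3.2. This contradicts the lower bound.
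\end{pf}

The block $\chi$ was defined without reference to a bracketing. Let $\varphi'$ be the linear form on $(M_1\boxtimes M_2)\boxtimes M_3$ which corresponds to $\varphi$ under the associativity constraint. By Proposition 3.4, it defines the same $\Psi$. The mirror image of the proposition identifies $\chi$ with the iterate of $\Y_x$ paired with $\varphi'$. Removing the common factor $\exp(\sum z_iP^{(i)})$, we obtain
\[\langle\varphi,\Y_x(\eta_1,z_1)\Y_x(\eta_2,z_2)\eta_3\rangle=\langle\varphi',\Y_x(\Y_x(\eta_1,z_1-z_2)\eta_2,z_2)\eta_3\rangle\]
for $z_1>z_2>z_1-z_2>0$. Since pure blocks span and $p$ is arbitrary, this holds for all $\varphi$. The proof of Theorem 1.3 is complete.

\section{Quasi--lisse algebras and Levi subalgebras}

\subsection{Symplectic directions} % 6.1
Let $\pi$ be the Poisson form on $T^*_xX$, and $U=T^*_xX/\operatorname{Ker}\pi$. Let $\beta\gamma(U)$ be the vertex algebra generated by $U$, with $u_{(k)}u'=\delta_{k0}\pi(u,u')\vac$ for $k\geq0$. The following is a Darboux lemma of a familiar kind (compare \cite{GS,Lo}).

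\begin{lemma}
Let $\omega'$ satisfy (H1).
\begin{enumerate}
\item By adding to $\omega'$ an element $\partial b$, $b\in K^2V$, one can arrange that $D=\frac12$ on $U$, without changing $D$ on $\operatorname{Ker}\pi$.
\item If this is done and (H2) holds, then $V_x=\beta\gamma(U)\otimes W$. The first factor splits off from the objects of $\C(V_x)$ and from intertwining operators between them.
\end{enumerate}
\end{lemma}
\begin{pf}
(1) By (2.2), $D-\frac12$ lies in $\mathfrak{sp}(U)$. It is therefore induced by $b_{(0)}$ for a quadratic element $b$, and $b_{(0)}$ vanishes on $\operatorname{Ker}\pi$. Adding $\partial b$ replaces $D$ by $D-b_{(0)}$.

(2) Lift a basis of $U$ to vectors $u_i\in V_x$ of weight $\frac12$. Suppose that
\[(u_i)_{(k)}u_j-\delta_{k0}\pi(u_i,u_j)\vac\in K^{n-2k}V_x\qquad\text{for }k\geq0\]
This holds for $n=1$. On $\operatorname{gr}V_x$, the modes of the $u_i$ satisfy the $\beta\gamma$ relations. So $\operatorname{gr}V_x$ is a sum of Fock modules, on which the non--negative modes act as partial derivatives.

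By the Jacobi identity, the leading terms of the above defects form a $2$--cocycle on the abelian Lie conformal algebra $\IC[\partial]\otimes U$, with values in $\operatorname{gr}V_x$. The basic complex of \cite{BKV} is here a sum of polynomial de Rham complexes, and so is acyclic in positive degrees. By the long exact sequence relating basic and reduced cohomology, the cocycle is a coboundary. We can therefore increase $n$ by adding to the $u_i$ elements of $K^{n+1}V_x$ of weight $\frac12$. Since weight spaces are finite--dimensional, the process stops, and gives an embedding of $\beta\gamma(U)$.

The non--negative modes of the $u_i$ lower weights. The Stone--von Neumann theorem thus writes each module as the tensor product of $\beta\gamma(U)$ and the joint kernel of these modes. By the Jacobi identity, intertwining operators preserve these kernels, and are determined by their restrictions to them.
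\end{pf}

\subsection{Proof of Corollary A} % 6.2
On an open leaf, $X_{\mathrm{red}}$ is smooth and symplectic. The derivations $L_0$ and $b_{(0)}$ of $R$ preserve the nilradical, so their values at $x$ are tangent to $X_{\mathrm{red}}$. We can thus choose $b\in V$ with $x\circ L_0=x\circ b_{(0)}$. Then $\omega'=\omega+\partial b$ satisfies (H1), and Lemma 6.1 (1) makes it satisfy (H2).

Since $\omega'-\omega$ is a derivative, $P=0$, and hence $S=1$. By Lemma 6.1 (2), $\wh R$ is a ring of power series in $\dim U$ variables over the completion of $W/C_2(W)$. As $\dim\wh R=\dim U$, this completion is Artinian. It is the product of the weight spaces of $W/C_2(W)$, so $W$ is $C_2$--cofinite. Theorem 1.3 gives the rest. \qed

\subsection{Proof of Corollary B} % 6.3
Homogeneity only depends on the completion, and it passes to quotients of $V$. It suffices therefore to treat the universal algebras.

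Let $V\to V'$ be a homomorphism of vertex algebras, and $y$ a point over $x$ at which the cotangent spaces are identified. Suppose that the ordered monomials in a basis of $T^*_y$ and its derivatives form a basis of $\operatorname{gr}V'$. The corresponding monomials span $\operatorname{gr}V$, so $\wh V\cong\wh{V'}$. The hypothesis on $V'$ holds in both cases below by the PBW theorem.

For $V=\W^\kappa(\g)$, we have $X=\h/\mathsf W$, where $\mathsf W$ is the Weyl group. Let $x$ be the image of $\mu\in\h$, chosen so that its centraliser $\lv$ is a standard Levi subalgebra. There is a homomorphism $\W^\kappa(\g)\to\W^{\kappa_\lv}(\lv)$ compatible with the Miura maps (\cite{BFN}, \cite[Thm.~A]{Ge}). It induces the map $\h/\mathsf W_\lv\to\h/\mathsf W$, which is \'etale at $\mu$. Shifting the Heisenberg fields of the centre of $\lv$ by constants is an automorphism which moves $\mu$ to the vertex. Since $\kappa$ is non--critical, $\W^{\kappa_\lv}(\lv)$ has a conformal vector, and we take for $\omega'$ its transform under this shift. Then $x$ is homogeneous, and $V_x\cong\W^{\kappa_\lv}(\lv)$.

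For $V=V^\kappa(\g)$, identify $X$ with $\g$. Up to conjugation, $x=\mu+e$, where $\mu$ and $\lv$ are as above, and $e\in\lv$ is nilpotent. The parabolic Wakimoto homomorphism \cite[\S6.3]{F} maps $V^\kappa(\g)$ to the tensor product of a $\beta\gamma$ system and $V^{\kappa_\lv}(\lv)$. It induces the moment map $T^*\mathcal N\times\lv\to\g$, where $\mathcal N$ is the big cell in the partial flag variety. This map is \'etale at $(0,x)$, since $\operatorname{ad}x$ is invertible on $\g/\lv$.

Shift $\mu$ to $0$ as before, and complete $e$ to an $\mathfrak{sl}_2$--triple $(e,h,f)$. Adding the appropriate multiple of $\partial h$ to the conformal vector gives the Kazhdan grading. It fixes $e$, and has positive weights on $\operatorname{Ker}\pi=\lv^e$. By Lemma 6.1 (1), $x$ is homogeneous. If $e=0$, then $V_x\cong\beta\gamma(U)\otimes V^{\kappa_\lv}(\lv)$.

In both cases, the tensor functors are given by Theorem 1.3 and Lemma 6.1 (2). \qed

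\subsection{The case of a Cartan subalgebra} % 6.4
Take $\lv=\h$ in Corollary B. A $C_1$--cofinite Heisenberg module is a Fock space tensored with a finite--dimensional module over the zero modes, which for $M_x$ is $F_x(M)$. Fusion is the tensor product of these spaces, with trivial associator, and the braiding is the flip composed with $e^{\pi\iota\Omega_0}$, where $\Omega_0$ is the inverse of the Heisenberg form. Thus $F_x$ is a tensor functor to vector spaces, and
\[\dim F_x(M\boxtimes N)=\dim F_x(M)\cdot\dim F_x(N)\]
for all $C_1$--cofinite modules over $V^\kappa(\g)$ or $\W^\kappa(\g)$. The corresponding $R$--matrix is $e^{\pi\iota\Omega_0}S$. For Weyl modules, this is the factorisation of the $R$--matrix through a Stokes matrix of (1.1) found in \cite{TLX}.

\end{document}
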